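\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[1]

\title[Isolation of the Weil representation of a lattice]{Superrigidity and isolation\\ of the Weil representation of a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathrm G}
\newcommand{\K}{\mathrm K}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Hh}{\mathcal H}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\begin{abstract}
We prove that each half of the Weil representation, restricted to a lattice in a real metaplectic group of rank at least three, is an isolated point of the unitary dual of that lattice, unless the lattice is commensurable with a conjugate of the Siegel modular group. Thus arithmetic groups can have isolated unitary representations of infinite dimension.
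\end{abstract}

\maketitle

\tableofcontents

\section{\bf Introduction.}

Kazhdan defined property (T) by requiring the trivial representation to be an isolated point of the unitary dual, and showed that this property passes from a Lie group to its lattices, \cite{Kazhdan}. Wang proved that in a group with property (T) all the finite dimensional irreducible unitary representations are isolated, \cite{Wang}. A simple Lie group usually has infinite dimensional isolated representations too, see \cite{Vogan}. Can a lattice have one?

The first source of such points for a Lie group, the integrable discrete series, is missing, because the regular representation of an infinite discrete group has no irreducible subrepresentation, \cite[Proposition 7.A.4]{BH}. To our knowledge no example was known for any lattice in a semisimple group. The question enters the study of generic representations through \cite[Theorem 2.5]{KLP}, and the remark closing section 3 of the arXiv version of \cite{DMV} takes it for granted that the isolated points of the dual of a discrete group are finite dimensional. There are natural candidates, however. By a theorem of Cowling and Steger, \cite{CS}, an irreducible unitary representation of a simple Lie group with finite center stays irreducible on every lattice, provided it is not square integrable.

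Let $\G$ be the metaplectic double cover of $\Sp_{2n}(\R)$ and let $\Gamma_\Z\subseteq\G$ be the preimage of $\Sp_{2n}(\Z)$. The Weil representation $\omega$ of $\G$ on $L^2(\R^n)$ is the sum of two irreducible representations $\omega^+$ and $\omega^-$, on the even and on the odd functions. Throughout, $n\geq 3$ and $\sigma$ stands for either of them.

\begin{thm}\label{isolation}
Let $\Gamma\subseteq \G$ be a lattice. Then $\sigma|_\Gamma$ is an isolated point of the unitary dual $\widehat\Gamma$ if and only if $\Gamma$ is not commensurable with a conjugate of $\Gamma_\Z$. For every $\Gamma$, some neighborhood of $\sigma|_\Gamma$ contains no other infinite dimensional representation.
\end{thm}

In particular $\sigma|_\Gamma$ is isolated whenever $\Gamma$ is cocompact. An isolated point is the spectrum of an ideal, and a separable $C^*$-algebra with one point in the spectrum is the algebra of compact operators, \cite{Rosenberg}. Hence we obtain an analogue of the Kazhdan projection.

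\begin{cor}
Suppose $\Gamma$ is not commensurable with a conjugate of $\Gamma_\Z$. Then the full group $C^*$-algebra $C^*(\Gamma)$ contains a projection which has rank one in $\sigma|_\Gamma$ and vanishes in every other irreducible representation.
\end{cor}

The proof of Theorem \ref{isolation} begins like Kazhdan's. Howe's theory of rank shows that $\sigma$ is isolated in $\widehat\G$. So if $\pi\in\widehat\Gamma$ is close to $\sigma|_\Gamma$, then $\Ind_\Gamma^\G\pi$ contains $\sigma$. For the trivial representation this would finish the argument. For $\sigma$ it gives only a $\Gamma$-map from the Schwartz space $\Ss(\R^n)$ to $\pi$. Such a map need not be bounded on $L^2(\R^n)$, as the classical theta series show. The next two theorems say that theta series are the only obstruction.

Let $\G$ act ergodically, on the right, on a standard probability space $(X,\mu)$, preserving $\mu$. Let $\Hh$ be a separable Hilbert space and let $c:X\times\G\to \mathrm U(\Hh)$ be a Borel cocycle, $c(x,gg')=c(x,g)c(xg,g')$. Then $\G$ acts unitarily on $L^2(X,\Hh)$ and on $L^2(X,\HS(\Hh))$, where $\HS(\Hh)$ is the space of Hilbert--Schmidt operators, by
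\[
(g\cdot s)(x)=c(x,g)s(xg),\qquad (g\cdot A)(x)=c(x,g)A(xg)c(x,g)^{-1}.
\]
The cocycle is called weakly mixing if the second representation has no non-zero invariant vector. Equivalently, there is no non-zero invariant subbundle of finite rank.

\begin{thm}\label{superrigidity}
Suppose $c$ is weakly mixing and $T:\sigma\to L^2(X,\Hh)$ is an isometric intertwining map. Then there is a measurable family of isometries $T_x$ from the space of $\sigma$ to $\Hh$ such that, for each $v$ and $g$ and for almost all $x$,
\[
(Tv)(x)=T_xv\qquad\text{and}\qquad c(x,g)T_{xg}=T_x\sigma(g).
\]
Thus the constant cocycle $\sigma$ is, up to cohomology, a direct summand of $c$.
\end{thm}

This is a statement of the same kind as the superrigidity theorems of Margulis and Zimmer, \cite{Margulis}, \cite{Zimmer}, but with an infinite dimensional unitary group as the target. We prove it by expanding one integral of degree four in $T$ in two ways. One expansion is a matrix coefficient of $L^2(X,\HS(\Hh))$, which decays by Howe's estimate. The other is the analytic continuation of a matrix coefficient of $L^2(X)$, which is too large unless the image of the Gaussian has constant length. The use of analytic continuation comes from Bernstein and Reznikov, \cite{BR99}, see also \cite{KS}. The comparison of two expansions is the crossing symmetry of \cite{KMP}.

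It remains to deal with finite dimensional $\pi$. Call $\ell\in\Ss'(\R^n)$ a \emph{theta distribution} for $\Gamma$ if $\omega(\Gamma)\ell$ is a bounded subset of a finite dimensional space. By pairing even theta distributions with Gaussians one gets holomorphic automorphic forms of weight $\frac12$ with values in unitary representations of $\Gamma$.

\begin{thm}\label{theta}
A lattice in $\G$ has a non-zero theta distribution if and only if it is commensurable with a conjugate of $\Gamma_\Z$.
\end{thm}

For lattices with cusps, questions of this kind belong to the theory of singular automorphic forms and are treated by Fourier expansion, \cite{HoweAut}, \cite{LiCusp}, \cite{Freitag}. A cocompact lattice offers no such expansion. We show instead that a theta distribution satisfies an addition formula. That formula produces an invariant Radon measure on the plane, similar to the diffraction measure of a crystal, \cite{Hof}, and the unique ergodicity of the horocycle flow excludes it. No congruence condition is needed.

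\section{\bf The Weil representation.}

The facts in this section may be found in \cite[chapters 1 and 4]{Folland}. We need them in all ranks, so let $\G_m$ be the metaplectic cover of $\Sp_{2m}(\R)$, let $\K_m$ be the preimage of $\Sp_{2m}(\R)\cap \mathrm O_{2m}$, and let $\omega_m$ be the Weil representation. We drop the index from $\omega_m$ when there is no risk of confusion. Inner products are linear in the first variable and are extended to $\Ss'\times\Ss$.

For $w=(p,q)\in\R^{2m}$ put
\[
\rho(w)v(\xi)=e^{2\pi i q\cdot \xi+\pi i p\cdot q}\,v(\xi+p)\qquad (v\in L^2(\R^m)).
\]
Then, with $[\cdot,\cdot]$ the standard symplectic form,
\[
\rho(w)\rho(w')=e^{\pi i[w,w']}\rho(w+w'),\qquad \omega(g)\rho(w)\omega(g)^{-1}=\rho(gw).
\]
The map $\phi\mapsto\rho(\phi)=\int\phi(w)\rho(w)\,dw$ is an isomorphism of $\Ss(\R^{2m})$ onto the space of operators with Schwartz kernels. The space of smooth vectors of $\omega$ is $\Ss(\R^m)$. Any $k$ of the variables determine a copy of $\G_k$ in $\G_m$, which acts in these variables by $\omega_k$.

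The Gaussian $v_0(\xi)=2^{m/4}e^{-\pi|\xi|^2}$ transforms under $\K_m$ by a character, which occurs in $\omega$ once. Also,
\begin{equation}\label{overlap}
\langle\rho(w)v_0,v_0\rangle=e^{-\pi|w|^2/2}.
\end{equation}
Up to scalars, the orbit of $v_0$ consists of the functions $e^{\pi i\, \xi\cdot z\xi}$, with $z$ in the Siegel upper half space. The orbit of $\xi_mv_0$ consists, up to scalars, of the products of these functions with non-zero complex linear forms.

Suppose now that $m=1$. For $a,b\in L^2(\R)$ set
\[
\chi_{a,b}(w)=\langle\rho(w)a,b\rangle,\qquad F_a(y)=\langle a,\rho(y)v_0\rangle .
\]
By the orthogonality relations and \eqref{overlap}, $\chi_{a,b}(w)e^{-\pi|w|^2/2}$ is the symplectic Fourier transform of $F_a\overline{F_b}$. Therefore
\begin{equation}\label{moyal}
\int_{\R^2}|\chi_{a,b}(w)|^2e^{-\pi|w|^2}\,dw=\int_{\R^2}|F_a(y)F_b(y)|^2\,dy .
\end{equation}
Let $e_0,e_1,\dots$ be the Hermite basis. For $0<s<1$ define $E_s:\Ss'(\R)\to\Ss(\R)$ by $E_se_k=s^ke_k$. Then
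\begin{equation}\label{mehler}
E_s\rho(y)v_0=e^{-\pi(1-s^2)|y|^2/2}\rho(sy)v_0 .
\end{equation}
Denote by $R_\theta$ the operator on $\Ss'(\R^2)$ which rotates the variable by the angle $\theta$. It commutes with $E_s\otimes E_s$ and with $\omega_1(g)\otimes\omega_1(g)$, $g\in\G_1$. We orient the rotation so that
\begin{equation}\label{rotation}
R_\theta^{-1}(1\otimes\rho(w))R_\theta=\rho(w\sin\theta)\otimes\rho(w\cos\theta).
\end{equation}

\section{\bf Two results from the theory of rank.}

Let $a_r\in\G_2$, $r\in\R$, be the one-parameter group with $\omega_2(a_r)v(\xi)=e^rv(e^r\xi)$. It covers $\diag(e^{-r},e^{-r},e^r,e^r)$. Let $\Xi(r)$ be the value of the Harish-Chandra function of $\SL_2(\R)$ at $\diag(e^r,e^{-r})$. Thus $\Xi(r)<1$ for $r>0$, and
\begin{equation}\label{xi}
\Xi(r)\leq C(1+r)e^{-r}\qquad (r\geq 0).
\end{equation}
The first result is due to Howe, \cite{HoweRank}. For the form used here see \cite[Theorem 1.1]{Oh}, applied to the two long positive roots, and \cite{CHH}.

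\begin{pro}\label{decay}
Let $\Pi$ be a unitary representation of $\Sp_4(\R)$ without non-zero invariant vectors. Then the restriction of $\Pi$ to a long root subgroup $\SL_2(\R)$ is tempered, and for any $\K_2$-invariant vectors $\eta$, $\eta'$,
\[
|\langle\Pi(a_r)\eta,\eta'\rangle|\leq\Xi(r)^2\,\|\eta\|\,\|\eta'\|\qquad(r\geq0).
\]
\end{pro}

The inequality also holds for representations of $\G_2$, because $\K_2$ contains the kernel of the covering.

The unipotent radical of the Siegel parabolic subgroup of $\G$ is a vector group, whose dual is the space of symmetric forms on $\R^n$. So each unitary representation of $\G$ has a spectral measure on that space. The second result is the case of rank one of the classification of the representations of low rank, \cite{HoweRank}, \cite{HoweSmall}, \cite{LiRank}. Recall that a representation is genuine if the non-trivial element of the kernel of the covering acts by $-1$.

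\begin{pro}\label{rankone}
In a genuine unitary representation of $\G$, the spectral subspace of the forms of rank at most one is $\G$-invariant. It is a direct sum of copies of $\omega^+$, $\omega^-$ and their complex conjugates.
\end{pro}

The following consequence is known, but we include a proof.

\begin{lem}\label{isolatedinG}
If a unitary representation $\Pi$ of $\G$ on a separable space weakly contains $\sigma$, then it contains $\sigma$.
\end{lem}

\begin{proof}
An irreducible representation which is weakly contained in a finite direct sum is weakly contained in one of the summands. The four representations in Proposition \ref{rankone} have disjoint sets of $\K_n$-types. Hence it is enough to show that $\sigma$ is not weakly contained in a genuine $\Pi$ whose spectral measure lives on the forms of rank at least two.

The null sets of that measure are $\GL_n(\R)$-invariant, and almost every translate of a form of rank at least two is non-degenerate on the first two coordinates. By Fubini's theorem, the forms which are degenerate there make up a null set. So $\Pi|_{\G_2}$ contains neither $\omega_2$ nor $\overline\omega_2$.

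Since $n\geq 3$, the group $\G$ contains the semidirect product of $\G_2$ and a Heisenberg group of dimension five. The center of the latter has no non-zero invariant vector, by \cite{HM}. The theorems of Stone--von Neumann and Mackey give
\[
\Pi|_{\G_2}\simeq(\omega_2\otimes\Pi_+)\oplus(\overline\omega_2\otimes\Pi_-),
\]
where $\Pi_\pm$ are unitary representations of $\Sp_4(\R)$. We have just seen that they have no non-zero invariant vectors. By Proposition \ref{decay}, $\Pi|_{\G_1}$ is tempered. But $\sigma|_{\G_1}$ contains $\omega_1^+$. The latter is not tempered, because the matrix coefficient of its Gaussian, $(\cosh r)^{-1/2}$, is not bounded by $\Xi(r)$, see \cite{CHH}.
\end{proof}

\section{\bf The image of the Gaussian has constant length.}

In this section the group is $\G_2$. It acts ergodically on $(X,\mu)$, the cocycle $c$ is weakly mixing, and $T:\omega_2^+\to L^2(X,\Hh)$ is an isometric intertwining map. Put
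\[
h(x)=\|(Tv_0)(x)\|,\qquad f=h^2 .
\]
These functions are $\K_2$-invariant, $\int f\,d\mu=1$, and $\|(T\omega(g)v_0)(x)\|=h(xg)$. Relations between functions on $X$ are understood to hold almost everywhere.

\begin{pro}\label{constant}
We have $f=1$.
\end{pro}

The main argument needs the fourth moment of $h$, which is not known in advance to be finite. So we begin with an estimate in the spirit of \cite{Agmon}.

\begin{lem}\label{moments}
The function $h$ belongs to $L^p(X)$ for all $2\leq p<4$.
\end{lem}

\begin{proof}
The projection of $\omega(g)v_0$ onto the line $\C v_0$ is the average of the vectors $\omega(kg)v_0$, $k\in\K_2$, against a character. Apply $T$ and take pointwise norms. This gives
\begin{equation}\label{meanvalue}
|\langle\omega(g)v_0,v_0\rangle|\,h(x)\leq\int_{\K_2}h(xkg)\,dk .
\end{equation}
Let $A_r\phi(x)=\int\!\!\int\phi(xka_rk')\,dk\,dk'$, and let $\mathbb E$ denote the projection onto the constants. Since $\langle\omega(a_r)v_0,v_0\rangle=1/\cosh r$, we have $h\leq(\cosh r)A_rh$.

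The norm of $A_r-\mathbb E$ is at most $\Xi(r)^2$ on $L^2(X)$, by Proposition \ref{decay}, and at most $2$ on $L^\infty(X)$. By interpolation it is at most $2\,\Xi(r)^{4/p}$ on $L^p(X)$. As $p<4$, \eqref{xi} allows us to fix $r$ so that $(\cosh r)(A_r-\mathbb E)$ has norm at most $\frac12$ on both $L^2(X)$ and $L^p(X)$.

Choose $\lambda$ so large that the set $Y=\{h>\lambda\}$ satisfies $\mu(Y)\cosh r\leq\frac14$. The operator $N=(\cosh r)1_YA_r1_Y$ preserves positivity and has norm at most $\frac34$ on both spaces. The function $h_1=1_Yh$ satisfies $h_1\leq Nh_1+\lambda\cosh r$. We iterate this inequality. Since $N^kh_1\to0$ in $L^2(X)$, we obtain
\[
h_1\leq\sum_{k\geq0}N^k(\lambda\cosh r).
\]
The series converges in $L^p(X)$, and $h\leq h_1+\lambda$.
\end{proof}

To reach the exponent four we insert a slowly varying weight and renormalize, as in Patterson's construction, \cite{Patterson}. Let $\|g\|$ be the operator norm of the image of $g$ in $\Sp_4(\R)$. Thus $\|g^{-1}\|=\|g\|$. Fix $\kappa$ such that $\|g\|^{-\kappa}$ is integrable on $\G_2$, and for $0<\delta\leq1$ set
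\[
\tilde h(x)=\int_{\G_2}h(xg)\|g\|^{-\kappa}\,dg,\qquad \tau_\delta=(1+\tilde h)^{-\delta},\qquad m_\delta=\int_X\tau_\delta^2f^2\,d\mu .
\]
The function $\tilde h$ is in $L^2(X)$ and $\tilde h(xg)\leq\|g\|^\kappa\tilde h(x)$. Hence
\begin{equation}\label{slow}
\|g\|^{-\kappa\delta}\leq\frac{\tau_\delta(xg)}{\tau_\delta(x)}\leq\|g\|^{\kappa\delta}.
\end{equation}
In particular $\tau_\delta$ is $\K_2$-invariant. Integration of \eqref{meanvalue} over a neighborhood of the identity shows that $h\leq C\tilde h$. So $0<m_\delta<\infty$, by Lemma \ref{moments}. Define
\[
\varphi_\delta(g)=\frac1{m_\delta}\int_X(\tau_\delta f)(xg)\,(\tau_\delta f)(x)\,d\mu(x).
\]
This is a positive definite $\K_2$-biinvariant function, and $\varphi_\delta(1)=1$.

\begin{lem}\label{crossing}
Along some sequence $\delta\to0$, the limit $\varphi(r)=\lim\varphi_\delta(a_r)$ exists for all $r\in\R$ and extends holomorphically to the strip $|\im r|<\frac\pi2$. If $0<\theta<\frac\pi4$ and $d>0$ is defined by $\cosh d=1/\cos2\theta$, then
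\begin{equation}\label{upper}
\varphi(2i\theta)\leq(\cosh d)^2\,\Xi(d)^2\leq C(1+d)^2 .
\end{equation}
\end{lem}

\begin{proof}
For $|\im\zeta|<\frac\pi4$ let $u_\zeta(\xi)=\sqrt2\,e^\zeta\exp(-\pi e^{2\zeta}|\xi|^2)$, $\xi\in\R^2$. Then $u_r=\omega(a_r)v_0$ for real $r$, and
\begin{equation}\label{gram}
\langle u_\zeta,u_\eta\rangle=\frac1{\cosh(\zeta-\bar\eta)} .
\end{equation}
The formula
\[
f_\zeta(x)=\langle (Tu_\zeta)(x),(Tu_{\bar\zeta})(x)\rangle
\]
defines a holomorphic function of $\zeta$ with values in $L^1(X)$, and $f_r(x)=f(xa_r)$ for real $r$.

If $\zeta$ stays in a compact set, then $u_\zeta$ is a bounded multiple of $\omega(g)v_0$, with $g$ in a compact set. So $|f_\zeta(x)|\leq Ch(xg)h(xg')$ with such $g$ and $g'$. By \eqref{slow} and the Cauchy--Schwarz inequality, $\|\tau_\delta f_\zeta\|_2^2\leq Cm_\delta$, locally uniformly in $\zeta$ and uniformly in $\delta$. Therefore $\tau_\delta f_\zeta$ is holomorphic with values in $L^2(X)$, and the functions
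\[
\Phi_\delta(z)=\frac1{m_\delta}\,\langle\tau_\delta f_{z/2},\tau_\delta f_{-\bar z/2}\rangle\qquad(|\im z|<\tfrac\pi2)
\]
form a normal family. Let $\varphi$ be their limit along a sequence $\delta\to0$. For real $r$ the integrand in $\Phi_\delta(r)$ is non-negative, so \eqref{slow} gives
\[
e^{-\kappa\delta|r|}\Phi_\delta(r)\leq\varphi_\delta(a_r)\leq e^{\kappa\delta|r|}\Phi_\delta(r).
\]
This proves the first assertion.

The Gaussians $u_{\pm i\theta}$ correspond to two scalar matrices in the Siegel half space. The diagonal $\SL_2(\R)\subseteq\Sp_4(\R)$ acts on the scalar matrices as on the hyperbolic plane, hence transitively on the pairs at a given distance. So there are $g\in\G_2$ and $d\geq0$ such that $u_{i\theta}$ is a multiple of $\omega(ga_d)v_0$ and $u_{-i\theta}$ is a multiple of $\omega(g)v_0$. By \eqref{gram}, $\|u_{\pm i\theta}\|^2=1/\cos2\theta$ and $\langle u_{i\theta},u_{-i\theta}\rangle=1$. Thus $\cosh d=1/\cos2\theta$.

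Let $P(x)$ be the operator $\eta\mapsto\langle\eta,(Tv_0)(x)\rangle(Tv_0)(x)$ on $\Hh$. Its Hilbert--Schmidt norm is $f(x)$, and $g\cdot P$ is obtained in the same way from $T\omega(g)v_0$. Hence
\[
|f_{i\theta}(x)|^2=(\cosh d)^2\,\big\langle(ga_d\cdot P)(x),(g\cdot P)(x)\big\rangle_{\HS}.
\]
The section $\tau_\delta P$ is a $\K_2$-invariant vector of $L^2(X,\HS(\Hh))$ with squared norm $m_\delta$. Multiply the last equality by $\tau_\delta(x)^2/m_\delta$, integrate, and use \eqref{slow}. The result is
\[
\Phi_\delta(2i\theta)\leq(\|ga_d\|\,\|g\|)^{\kappa\delta}(\cosh d)^2\,\frac{\langle a_d\cdot(\tau_\delta P),\tau_\delta P\rangle}{m_\delta}.
\]
Since $c$ is weakly mixing, Proposition \ref{decay} bounds the fraction by $\Xi(d)^2$. Now let $\delta\to0$ and apply \eqref{xi}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{constant}]
Identify $\R^4$ with $\C^2$ by $(p,q)\mapsto(p_1+ip_2,q_1-iq_2)$. The symplectic form becomes the real part of the determinant. This embeds $\SL_2(\C)$ in $\Sp_4(\R)$, so that $\mathrm{SU}_2$ consists of orthogonal matrices and $\diag(e^{-r},e^r)$ is the image of $a_r$. By the Cartan decomposition and Lemma \ref{crossing}, the restrictions of the $\varphi_\delta$ to $\SL_2(\C)$ converge pointwise to a continuous positive definite $\mathrm{SU}_2$-biinvariant function. The Bochner--Godement theorem expresses it as an average of positive definite spherical functions:
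\begin{equation}\label{bochner}
\varphi(r)=\int\frac{\sinh2\nu r}{\nu\sinh2r}\,dm(\nu).
\end{equation}
Here $m$ is a probability measure on $[0,1]\cup i[0,\infty)$, and $\nu=1$ corresponds to the trivial representation.

Both $\varphi$ and the integrands in \eqref{bochner} are Fourier transforms of probability measures on $\R$, and they are holomorphic for $|\im r|<\frac\pi2$. Such a function is given by its Fourier--Laplace integral in the whole strip, \cite[Theorem 7.1.1]{Lukacs}. Therefore, by Tonelli's theorem, \eqref{bochner} remains valid at $r=2i\theta$. Since $\sin4\theta\leq2\cos 2\theta=2/\cosh d$, the estimate \eqref{upper} yields
\[
\int\frac{\sin4\nu\theta}{\nu}\,dm(\nu)\leq\frac{2C(1+d)^2}{\cosh d}.
\]
The integrand is positive. Let $\theta\to\frac\pi4$, so that $d\to\infty$. By Fatou's lemma, $\int\nu^{-1}\sin\pi\nu\,dm(\nu)=0$. The function $\nu^{-1}\sin\pi\nu$ is strictly positive on $[0,1)\cup i[0,\infty)$. Hence $m$ is concentrated at $\nu=1$, and $\varphi=1$.

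Put $q_\delta=(\int\tau_\delta f\,d\mu)^2/m_\delta\leq1$. Proposition \ref{decay}, applied to the functions on $X$ of mean zero, shows that
\[
\varphi_\delta(a_1)\leq q_\delta+\Xi(1)^2(1-q_\delta).
\]
So $q_\delta\to1$ along our sequence. By monotone convergence, $\int\tau_\delta f\,d\mu\to1$ and $m_\delta\to\int f^2\,d\mu$. Thus $\int f^2\,d\mu=1=\int f\,d\mu$, which means that $f=1$.
\end{proof}

\section{\bf The equality $\Hom_\G(\sigma,\Ind_\Gamma^\G\pi)=\Hom_\Gamma(\sigma,\pi)$.}

\begin{proof}[Proof of Theorem \ref{superrigidity}]
By \cite{HM}, a $\G_2$-invariant vector in a unitary representation of $\G$ is $\G$-invariant. Hence the action of $\G_2$ is ergodic and the restriction of $c$ to $\G_2$ is weakly mixing.

Let $e$ be the unit vector proportional to $v_0$ if $\sigma=\omega^+$, and to $\xi_nv_0$ if $\sigma=\omega^-$. Since $n\geq3$, this vector is the product of the Gaussian in the first two variables and a unit vector $e'\in L^2(\R^{n-2})$. Proposition \ref{constant}, applied to the map $v\mapsto T(v\otimes e')$, shows that $\|(Te)(x)\|=1$. Therefore the continuous sesquilinear map
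\[
\beta(v,v')=\langle (Tv)(\cdot),(Tv')(\cdot)\rangle-\langle v,v'\rangle\in L^1(X)
\]
satisfies $\beta(v,v)=0$ for all $v\in\C\,\sigma(\G)e$.

These vectors are the functions $l(\xi)e^{\pi i\,\xi\cdot z\xi}$, where $l$ is a constant in the even case and a linear form in the odd case. They depend holomorphically on $(l,z)$ and span a dense subspace. A function of two points of a connected complex manifold, which is holomorphic in the first, antiholomorphic in the second and zero on the diagonal, is zero. Hence $\beta=0$.

Let $(v_k)$ be an orthonormal basis of the space of $\sigma$. For almost every $x$ the vectors $(Tv_k)(x)$ are orthonormal, and we define $T_xv_k=(Tv_k)(x)$. Then $(Tv)(x)=T_xv$ for each $v$. The second formula of the theorem says that $T$ intertwines the two actions.
\end{proof}

Let $\Gamma\subseteq\G$ be a lattice and let $\pi$ be a unitary representation of $\Gamma$ on a separable space $\Hh$. We realize $\Ind_\Gamma^\G\pi$, by right translations, on the functions $s:\G\to\Hh$ such that $s(\gamma g)=\pi(\gamma)s(g)$ and $\|s\|\in L^2(\Gamma\backslash\G)$. By the Sobolev lemma its smooth vectors are smooth functions, and evaluation at a point is continuous on them. So each $T\in\Hom_\G(\sigma,\Ind_\Gamma^\G\pi)$ defines a continuous $\Gamma$-map
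\begin{equation}\label{evaluation}
A:\Ss(\R^n)^\pm\to\Hh,\qquad Av=(Tv)(1),
\end{equation}
and $(Tv)(g)=A\sigma(g)v$.

\begin{cor}\label{reciprocity}
If $\pi$ has no non-zero finite dimensional subrepresentation, then $A$ is a multiple of an isometry. Hence $T\mapsto A$ is a bijection onto the space $\Hom_\Gamma(\sigma,\pi)$ of bounded intertwining maps.
\end{cor}

\begin{proof}
A Borel section of $\G\to X=\Gamma\backslash\G$ identifies $\Ind_\Gamma^\G\pi$ with $L^2(X,\Hh)$, for a cocycle $c$. Then $L^2(X,\HS(\Hh))$ is $\Ind_\Gamma^\G(\pi\otimes\overline\pi)$. Its invariant vectors correspond to the Hilbert--Schmidt operators commuting with $\pi$, and these are zero. We may assume that $T$ is isometric. By Theorem \ref{superrigidity}, the continuous function $\|(Tv)(g)\|$ equals $\|v\|$ almost everywhere, hence at $g=1$. Conversely, a bounded $A$ defines $T$ by the formula following \eqref{evaluation}.
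\end{proof}

\section{\bf Theta distributions for a cocompact lattice in $\G_1$.}

The theta distributions for a lattice form a vector space, which depends only on the commensurability class of the lattice. This space is the union of the finite dimensional invariant subspaces of $\Ss'$ which carry an invariant inner product.

In this section $\Delta\subseteq\G_1$ is a cocompact lattice and $\Theta\subseteq\Ss'(\R)$ is its space of theta distributions. Given such a subspace $V\subseteq\Theta$, with an orthonormal basis $(\ell_j)$, put $Q_V(v)=\sum_j|\langle\ell_j,v\rangle|^2$. This form is $\Delta$-invariant. By Schur's lemma,
\begin{equation}\label{schur}
\int_{\Delta\backslash\G_1}Q_V(\omega(g)v)\,dg=c_+\|v^+\|^2+c_-\|v^-\|^2\qquad(v\in\Ss(\R)),
\end{equation}
where $v^\pm$ are the even and odd parts of $v$. If $V\neq0$, then $c_++c_->0$.

If $V$ is generated by $\ell\neq0$, then finitely many translates of $\ell$ span $V$. Hence, for every sufficiently large compact set $\Omega\subseteq\G_1$ and for one of the two signs,
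\begin{equation}\label{secondmoment}
C^{-1}\|v^\pm\|^2\leq\int_\Omega|\langle\ell,\omega(g)v\rangle|^2\,dg\leq C\|v\|^2\qquad(v\in\Ss(\R)).
\end{equation}

\begin{lem}\label{finite}
For any finite dimensional unitary representation $U$ of $\Delta$, the space $\Hom_\Delta(U,\Ss'(\R))$ is finite dimensional.
\end{lem}

\begin{proof}
The adjoint of an element of this space is a $\Delta$-map $A:\Ss(\R)\to U$. By \eqref{schur}, the formula $(Tv)(g)=A\omega(g)v$ defines a bounded intertwining map $T:\omega_1\to\Ind_\Delta^{\G_1}U$, which determines $A$. Since $\Delta$ is cocompact, the induced representation has finite multiplicities, \cite[chapter 1]{GGP}.
\end{proof}

We also need a bound on a fourth moment. We obtain it by the positivity argument of \cite{BR04}, applied to the dual pair $(\SL_2(\R),\mathrm O_2)$.

\begin{lem}\label{fourthmoment}
If $\ell\in\Theta$ is even and $\Omega\subseteq\G_1$ is compact, then
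\[
\sup_{y\in\R^2}\int_\Omega|\langle\ell,\omega(g)\rho(y)v_0\rangle|^4\,dg<\infty .
\]
\end{lem}

\begin{proof}
Let $V$ be generated by $\ell$, and for $\Psi\in\Ss(\R^2)$ put
\[
B(\Psi)=\int_{\Delta\backslash\G_1}\sum_{j,k}\big|\langle\ell_j\otimes\ell_k,(\omega(g)\otimes\omega(g))\Psi\rangle\big|^2\,dg .
\]
This is a continuous $\G_1$-invariant form, and
\[
B(v\otimes v')=\int_{\Delta\backslash\G_1} Q_V(\omega(g)v)\,Q_V(\omega(g)v')\,dg .
\]
So we have to bound $B(\Psi_y)$, where $\Psi_y=\rho(y)v_0\otimes\rho(y)v_0$.

The value $B(\Psi)$ depends only on the part of $\Psi$ which is even in each variable. The space of such functions is the sum, over $k\geq0$, of the spaces of radial functions multiplied by $\cos2k\alpha$, where $\alpha$ is the polar angle. These spaces are irreducible and pairwise inequivalent under $\G_1$, \cite{KV}. Let $P_k$ be the corresponding orthogonal projections. By Schur's lemma there are $D_k\geq0$ such that
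\[
B(\Psi)=\sum_{k\geq0}D_k\|P_k\Psi\|^2 .
\]

First take $\Psi(\xi)=\sqrt2\exp(-\pi e^{2r}\xi_1^2-\pi e^{-2r}\xi_2^2)$. This is the tensor product of two $\G_1$-translates of $v_0$. The function $Q_V(\omega(g)v_0)$ is bounded, because $\Delta\backslash\G_1$ is compact. Hence $B(\Psi)$ is bounded independently of $r$. With $L=\sinh2r$, a Gaussian integral gives
\begin{align*}
\sum_{k\geq0}\|P_k\Psi\|^2\cos2k\theta&=\langle R_\theta\Psi,\Psi\rangle=(1+L^2\sin^2\theta)^{-1/2}\\
&=\frac2\pi\int_0^\infty\frac{du}{1+u^2+L^2\sin^2\theta}.
\end{align*}
If $a=\sqrt{1+u^2}$ and $b=\sqrt{a^2+L^2}$, then the last integrand equals
\[
\frac1{ab}\sum_{k\in\Z}\Big(\frac{b-a}{b+a}\Big)^{|k|}e^{2ik\theta}.
\]
All the coefficients are positive. For $u\leq1$ and $L\geq1$ we have $ab\leq3L$ and $(b-a)/(b+a)\geq(1+3/L)^{-2}$. Thus $\|P_k\Psi\|^2\geq C^{-1}L^{-1}$ for $k\leq L$, and we conclude that
\begin{equation}\label{average}
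\sum_{k\leq L}D_k\leq CL\qquad(L\geq1).
\end{equation}

Now take $\Psi_y$ and let $L=1+|y|$. By \eqref{overlap},
\[
\langle R_\theta\Psi_y,\Psi_y\rangle=\exp(-2\pi|y|^2(1-\cos\theta)).
\]
The $L^1$-norm of this function of $\theta$ is at most $C/L$, and that of its second derivative is at most $CL$. The number $\|P_k\Psi_y\|^2$ does not exceed the sum of its Fourier coefficients of orders $\pm2k$. Hence $\|P_k\Psi_y\|^2\leq C\min(L^{-1},Lk^{-2})$. We sum over dyadic ranges of $k$, using \eqref{average}, and see that $B(\Psi_y)\leq C$.
\end{proof}

For $\ell,\ell'\in\Ss'(\R)$ define the tempered distribution $\chi_{\ell,\ell'}$ on $\R^2$ by $\chi_{\ell,\ell'}(\phi)=\langle\rho(\phi)\ell,\ell'\rangle$. This extends the notation of section 2. The resulting map $\Ss'(\R)\otimes\overline{\Ss'(\R)}\to\Ss'(\R^2)$ is injective and $\G_1$-equivariant. Here and below tensor products of spaces of distributions are algebraic.

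\begin{lem}\label{nomeasure}
If a distribution in the image of $\Theta\otimes\overline\Theta$ is a complex Radon measure, then it is zero.
\end{lem}

\begin{proof}
The translates of this measure under $\Delta$ span a finite dimensional space of Radon measures, with an invariant inner product. Let $\lambda_1,\dots,\lambda_k$ be an orthonormal basis. The total variation of the vector valued measure $\lambda=(\lambda_1,\dots,\lambda_k)$ is $\Delta$-invariant. The horocycle flow on a compact quotient of $\SL_2(\R)$ is uniquely ergodic, \cite{Furstenberg}. Equivalently, every $\Delta$-invariant positive Radon measure on $\R^2\setminus\{0\}$ is a multiple of Lebesgue measure.

So, away from the origin, $\lambda$ has a bounded density, which transforms by a unitary representation $U$ of $\Delta$. This density is a vector of $\Ind_\Delta^{\G_1}U$ fixed by a unipotent one-parameter subgroup. By \cite{HM} it is fixed by $\G_1$, that is, it is constant. Thus our measure is $\G_1$-invariant. The corresponding element of $\Theta\otimes\overline\Theta$ is then a continuous $\G_1$-invariant sesquilinear form of finite rank on $\Ss(\R)$. It is zero, since $\omega_1^\pm$ are irreducible and infinite dimensional.
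\end{proof}

The next proposition says that there is no addition formula for $\Delta$.

\begin{pro}\label{noaddition}
Let $\psi\in\Theta\otimes\Theta$ be even in each variable. Suppose that $R_\theta\psi\in\Theta\otimes\Theta$ for some $\theta$ with $\sin\theta\cos\theta\neq0$. Then $\psi=0$.
\end{pro}

\begin{proof}
Suppose $\psi\neq0$, and write
\[
\psi=\sum_ia_i\otimes b_i,\qquad R_\theta\psi=\sum_jc_j\otimes d_j ,
\]
where all the factors are in $\Theta$, the $a_i$ and $b_i$ are even, the $c_j$ are non-zero, and the $d_j$ are linearly independent. Choose $\Omega$ so that \eqref{secondmoment} holds for each $c_j$. For $g\in\Omega$ and $\frac12<s<1$ put $t=1-s^2$, and write $\tilde\ell=E_s\omega(g)^{-1}\ell$ for $\ell\in\Ss'(\R)$. The operator $E_s\omega(g)^{-1}\otimes E_s\omega(g)^{-1}$ commutes with $R_\theta$. Hence, by \eqref{rotation},
\begin{equation}\label{twoways}
\sum_{j,k}\langle\tilde c_j,\tilde c_k\rangle\,\chi_{\tilde d_j,\tilde d_k}(w)=\sum_{i,i'}\chi_{\tilde a_i,\tilde a_{i'}}(w\sin\theta)\,\chi_{\tilde b_i,\tilde b_{i'}}(w\cos\theta).
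\end{equation}
Replace $w$ by $g^{-1}w$, multiply by $t$ and integrate over $g\in\Omega$. Denote the resulting function of $w$ by $J_s$.

We estimate $J_s$ by means of the right hand side. For an even $\ell\in\Theta$, formula \eqref{mehler} and Lemma \ref{fourthmoment} give
\[
\int_\Omega\int_{\R^2}|F_{\tilde\ell}(y)|^4\,dy\,dg\leq C\int_{\R^2}e^{-2\pi t|y|^2}\,dy\leq\frac Ct .
\]
By \eqref{moyal} and the Cauchy--Schwarz inequality,
\[
\int_\Omega\int_{\R^2}|\chi_{\tilde a_i,\tilde a_{i'}}(w)|^2e^{-\pi|w|^2}\,dw\,dg\leq\frac Ct ,
\]
and the same holds for the $b_i$. Since $\sin\theta$ and $\cos\theta$ are non-zero, one more application of that inequality shows that $J_s$ is bounded in $L^1$ on each compact subset of $\R^2$, uniformly in $s$.

We compute a limit of $J_s$ by means of the left hand side. Let
\[
M_{jk}(s)=t\int_\Omega\langle\tilde c_j,\tilde c_k\rangle\,dg .
\]
By \eqref{secondmoment}, the diagonal entries
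\[
M_{jj}(s)=t\sum_{m\geq0}s^{2m}\int_\Omega|\langle c_j,\omega(g)e_m\rangle|^2\,dg
\]
lie between two positive constants. So $t\int_\Omega|\langle\tilde c_j,\tilde c_k\rangle|\,dg$ is bounded, and along some sequence $s\to1$ the matrix $M(s)$ converges to a matrix $M\neq0$. For $\phi\in C_c^\infty(\R^2)$,
\[
\int_{\R^2}\phi(w)\,\chi_{\tilde d_j,\tilde d_k}(g^{-1}w)\,dw=\langle\rho(\phi)\,\omega(g)\tilde d_j,\omega(g)\tilde d_k\rangle .
\]
The $d_j$ belong to a Sobolev space of some negative order for the Hermite operator. In this space $\omega(g)\tilde d_j=\omega(g)E_s\omega(g)^{-1}d_j$ tends to $d_j$ as $s\to1$, uniformly for $g\in\Omega$. Since $\rho(\phi)$ has a Schwartz kernel, we conclude that along our sequence
\[
J_s\longrightarrow\sum_{j,k}M_{jk}\,\chi_{d_j,d_k}
\]
in the sense of distributions. The limit is non-zero, because the $d_j$ are linearly independent. It is a Radon measure, by the $L^1$ bound. This contradicts Lemma \ref{nomeasure}.
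\end{proof}

\section{\bf The lattices which have theta distributions.}

We first recall the finite Weil representations of $\Gamma_\Z$, in the model used for the quantization of the torus, \cite{HB}.

\begin{lem}\label{torus}
There are finite dimensional unitary representations $\pi_N$ of $\Gamma_\Z$, $N=2,4,6,\dots$, and continuous $\Gamma_\Z$-maps $A_N:\Ss(\R^n)\to\pi_N$, such that
\[
\lim_{N\to\infty}\langle A_Nv,A_Nv'\rangle=\langle v,v'\rangle\qquad(v,v'\in\Ss(\R^n)).
\]
\end{lem}

\begin{proof}
Let $V_N$ be the space of the tempered distributions fixed by $\rho(w)$ for all $w\in\sqrt N\,\Z^{2n}$. It is $\Gamma_\Z$-invariant and has the basis
\[
\ell_a=N^{-n/4}\sum_{k\in a+N\Z^n}\delta_{k/\sqrt N}\qquad(a\in\Z^n/N\Z^n).
\]
Declare this basis orthonormal. The operators $\rho(w)$, $w\in N^{-1/2}\Z^{2n}$, act on $V_N$ unitarily and irreducibly, and $\Gamma_\Z$ permutes them by conjugation. So $\Gamma_\Z$ preserves the inner product up to a positive character. This character is trivial, because the abelianization of $\Gamma_\Z$ is finite. Let $\pi_N$ be the representation on $V_N$ and let $A_N$ be the adjoint of the inclusion $V_N\subseteq\Ss'(\R^n)$. Then
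\[
\langle A_Nv,A_Nv'\rangle=N^{-n/2}\sum_{k\equiv k'\ (\mathrm{mod}\ N)}v(k/\sqrt N)\,\overline{v'(k'/\sqrt N)} .
\]
The terms with $k=k'$ form a Riemann sum for $\langle v,v'\rangle$. In the other terms the two arguments are at least $\sqrt N$ apart, so their sum tends to zero by rapid decay.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theta}]
The spaces $V_N$ show that the condition is sufficient.

Let $\Gamma$ be any lattice. We may assume that it contains the kernel of the covering. We use the Arithmeticity Theorem, \cite[chapter IX]{Margulis}, and the classification of the groups of type $C_n$, \cite[section 2.3]{PR}. They provide a totally real field $F$, a quaternion algebra $D$ over $F$, and a non-degenerate hermitian form on $D^n$, with the following properties. The isometry group $\mathbf G$ of the form is $\Sp_{2n}(\R)$ at one real place and is compact at the other real places. The image of $\Gamma$ is commensurable with the group of integral points of $\mathbf G$. We view $F$ as a subfield of $\R$ by means of the first place.

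If $D$ splits over $F$, then $\mathbf G$ is split. In that case $F=\Q$ and $\Gamma$ is commensurable with a conjugate of $\Gamma_\Z$. Suppose therefore that $D$ is a division algebra. Then the elements of norm one in an order of $D$ form a cocompact lattice in $\SL_2(\R)$. Let $\Delta\subseteq\G_1$ be its preimage, and let $\Theta$ be as in the previous section.

Choose a basis in which the form is $\sum\alpha_j\bar x_jx_j$, $\alpha_j\in F^\times$. Multiplication of a basis vector by an element of $D^\times$ multiplies $\alpha_j$ by the reduced norm, which may have either sign in $\R$. So we may assume that all the $\alpha_j$ are positive. Over $\R$ we divide the basis vectors by $\sqrt{\alpha_j}$ and choose an isomorphism $D\otimes_F\R\simeq M_2(\R)$. This identifies $\mathbf G(\R)$ with the symplectic group of the sum of $n$ standard planes. The automorphisms of $\Sp_{2n}(\R)$ come from similitudes, and the sign of a multiplier can be absorbed in the choice of the isomorphism with $M_2(\R)$. Thus, after conjugating $\Gamma$, we are in the following situation.
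\begin{enumerate}
\item[(a)] The copy of $\G_1$ attached to any one variable meets $\Gamma$ in a lattice commensurable with $\Delta$.
\item[(b)] The preimage $\Lambda\subseteq\G$ of $\mathbf G(F)$ is dense and commensurates $\Gamma$.
\item[(c)] Up to scalars, $\omega(\Lambda)$ contains the changes of sign of the variables and a rotation $R_\theta$ of the first two variables with $\sin\theta\cos\theta\neq0$.
\end{enumerate}
The rotation in (c) comes from the infinite group of the $F$-rational rotations of the quadratic form $\alpha_1x_1^2+\alpha_2x_2^2$.

Let $\Theta_\Gamma\subseteq\Ss'(\R^n)$ be the space of theta distributions for $\Gamma$. By (b) it is $\Lambda$-invariant. For $\ell\in\Theta_\Gamma$ and $u\in\Ss(\R^{n-2})$, let $\ell_u\in\Ss'(\R^2)$ be the result of pairing $\ell$ with $u$ in the last $n-2$ variables. We claim that
\begin{equation}\label{finiterank}
\ell_u\in\Theta\otimes\Theta .
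\end{equation}
Indeed, let $U$ be the span of $\omega(\Gamma)\ell$. Pairing with a Schwartz function of all the variables except the $j$-th is a map $U\to\Ss'(\R)$ which commutes with the $j$-th lattice in (a). By Lemma \ref{finite}, the images of all these maps span a finite dimensional space $U_j\subseteq\Theta$. Hence $\ell_u\in U_1\otimes U_2$.

Suppose $\Theta_\Gamma\neq0$. By (b), its annihilator in $\Ss(\R^n)$ is a proper closed $\G$-invariant subspace. So the annihilator consists of functions of a single parity. Since $n\geq3$, the products $v_1\otimes v_2\otimes u$, with $v_1,v_2\in\Ss(\R)$ even, include non-zero functions of both parities. Therefore some $\ell\in\Theta_\Gamma$ does not vanish on one of them. By (c) we may replace $\ell$ by its part which is even in each of the first two variables.

Then $\psi=\ell_u$ is non-zero and even in each variable. Also $R_\theta\psi=(R_\theta\ell)_u$, where $R_\theta\ell\in\Theta_\Gamma$. By \eqref{finiterank}, both $\psi$ and $R_\theta\psi$ belong to $\Theta\otimes\Theta$. This contradicts Proposition \ref{noaddition}.
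\end{proof}

\section{\bf The neighborhoods of $\sigma|_\Gamma$ in $\widehat\Gamma$.}

\begin{proof}[Proof of Theorem \ref{isolation}]
The representation $\sigma|_\Gamma$ is irreducible by \cite{CS}. Suppose that it lies in the closure of a set $S\subseteq\widehat\Gamma\setminus\{\sigma|_\Gamma\}$. Since $\widehat\Gamma$ is second countable, we may assume that $S$ is countable. Induction preserves weak containment, \cite[Theorem F.3.5]{BHV}, and
\[
\sigma\subseteq\sigma\otimes L^2(\Gamma\backslash\G)=\Ind_\Gamma^\G(\sigma|_\Gamma).
\]
So $\sigma$ is weakly contained in $\bigoplus_{\pi\in S}\Ind_\Gamma^\G\pi$. By Lemma \ref{isolatedinG}, it is contained in $\Ind_\Gamma^\G\pi$ for some $\pi\in S$.

If $\pi$ were infinite dimensional, then Corollary \ref{reciprocity} would give $\pi\simeq\sigma|_\Gamma$, which is excluded. Thus $S$ has a finite dimensional member, and the last assertion of the theorem follows. Moreover, the adjoint of the map \eqref{evaluation} embeds this $\pi$ in $\Ss'(\R^n)$. Hence $\Gamma$ has a non-zero theta distribution. By Theorem \ref{theta}, it is commensurable with a conjugate of $\Gamma_\Z$. Consequently $\sigma|_\Gamma$ is isolated for all the other lattices.

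Conversely, suppose that $\Gamma$ is commensurable with a conjugate of $\Gamma_\Z$. After a conjugation, $\Gamma_0=\Gamma\cap\Gamma_\Z$ has finite index in $\Gamma$. By Lemma \ref{torus},
\[
\langle\pi_N(\gamma)A_Nv,A_Nv\rangle\longrightarrow\langle\omega(\gamma)v,v\rangle\qquad(\gamma\in\Gamma_0,\ v\in\Ss(\R^n)).
\]
So $\sigma|_{\Gamma_0}$ is weakly contained in $\bigoplus_N\pi_N|_{\Gamma_0}$. Since $\sigma|_\Gamma\subseteq\Ind_{\Gamma_0}^\Gamma(\sigma|_{\Gamma_0})$, the representation $\sigma|_\Gamma$ is weakly contained in the sum of the finite dimensional representations $\Ind_{\Gamma_0}^\Gamma(\pi_N|_{\Gamma_0})$. It therefore lies in the closure of the set of their irreducible constituents, and is not isolated.
\end{proof}

\end{document}
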